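# Countable Lebesgue spectrum for time-changes of unipotent flows and for horocycle flows in variable negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every time-change of an ergodic unipotent flow on a finite-volume quotient of a semisimple Lie group has countable Lebesgue spectrum, provided the logarithm of its generator is bounded together with two derivatives. No smallness condition, compactness, unique ergodicity or spectral gap is needed. The same conclusion holds for the unit-speed horocycle flow of every closed oriented surface of negative curvature. We also show that the mixing exponent of a unipotent flow, truncated at 1, is invariant under smooth time-changes, and we obtain sharp correlation asymptotics for smooth time-changes on every compact hyperbolic surface. The proofs straighten sheared arcs exactly, using geodesic renormalization as in work of Ravotti.

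## 1. Introduction

Let $h=(h_t)$ be a flow preserving a probability measure $\mu$. Let $\alpha>0$ be a function, always normalized by $\mu(\alpha)=1$. The *time-change* $h^\alpha$ is defined by
$$h^\alpha_{\tau(x,t)}x=h_tx,\qquad \tau(x,t)=\int_0^t\alpha(h_ux)\,du .$$
It preserves $\mu^\alpha=\alpha\mu$. We write
$$C_{f_1,f_2}(t)=\int f_1\circ h_t\cdot\overline{f_2}\,d\mu=\int_{\mathbb R} e^{i\lambda t}\,d\sigma_{f_1,f_2}(\lambda),$$
and $C^\alpha_{f_1,f_2}$ for the correlations of $(h^\alpha,\mu^\alpha)$. A flow has *countable Lebesgue spectrum* if its representation on mean-zero $L^2$ functions is a countably infinite sum of copies of the regular representation of $\mathbb R$.

### Previous results on the spectrum

Katok and Thouvenot [KT, Conjecture 6.8] conjectured that sufficiently smooth time-changes of horocycle flows have countable Lebesgue spectrum.

* **Compact surfaces of constant curvature.** Absolute continuity is due to Forni–Ulcigrai [FU] and Tiedra de Aldecoa [T1, T2]. The Lebesgue maximal spectral type is due to [FU], and the infinite multiplicity to Fayad–Forni–Kanigowski [FFK].
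* **Non-compact surfaces and general unipotent flows.** Tiedra de Aldecoa [T1] and Simonelli [S] proved absolute continuity under Kushnirenko's smallness condition $\|X\alpha/\alpha\|_\infty<1$, with $X$ as in Theorem A below. Simonelli removed the condition for uniquely ergodic flows. She left open whether spectral results hold in the non-compact setting without a condition of this type [S, §3.1].
* **Variable negative curvature.** Marcus proved unique ergodicity [M1] and mixing [M2]. Tiedra de Aldecoa [T3] proved absolute continuity for certain $C^1$ reparametrizations of the uniformly expanding (Margulis) parametrization. By Katok's entropy rigidity theorem [K], the unit-speed parametrization is of this type only in constant curvature.

Our main theorem determines the spectrum in the last two settings.

**Theorem A.** *The following flows have countable Lebesgue spectrum.*

*(a) The time-change $h^\alpha$ of any ergodic unipotent flow $h_t=\exp(tU)$ on $G/\Gamma$. Here $G$ is a connected semisimple Lie group, $\Gamma$ is any lattice, and $\alpha$ is a positive $C^2$ function such that $\alpha,\,1/\alpha,\,X\alpha,\,X^2\alpha$ are bounded for some $X\in\mathfrak g$ with $[X,U]=U$.*

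*(b) The unit-speed horocycle flow of any closed oriented $C^\infty$ surface of negative curvature, with its unique invariant probability measure, and all its $C^2$ time-changes.*

*(c) The unit-speed flow along the strong unstable foliation of any topologically mixing $C^\infty$ Anosov flow on a closed manifold with one-dimensional oriented unstable bundle, with its unique invariant probability measure, and all its $C^2$ time-changes.*

An element $X$ as in (a) exists by the Jacobson–Morozov theorem. If $G/\Gamma$ is compact, (a) covers every $C^2$ time-change.

### Quantitative results

Ravotti [R2] showed that if a unipotent flow mixes at a polynomial rate, so do its admissible time-changes, with a substantial loss in the exponent. He asked whether the optimal exponent is independent of the time-change.

Let $\mathcal C$ be the algebra of smooth functions on $G/\Gamma$ whose derivatives of all orders $\ge0$ along $\mathfrak g$ are bounded. Let $\eta(\alpha)$ be the supremum of the $\eta\in[0,1]$ such that $C^\alpha_{f_1,f_2}(t)=O(t^{-\eta})$ for all $f_1,f_2\in\mathcal C$ of $\mu^\alpha$-mean zero.

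**Theorem B.** *In the setting of Theorem A(a), if $\alpha,1/\alpha\in\mathcal C$, then $\eta(\alpha)=\eta(1)$.*

This answers the question for exponents up to 1. We do not decide whether rates faster than $1/t$ are preserved.

Now consider a compact hyperbolic surface with first positive Laplace eigenvalue $\lambda_1$. Put $\nu_0=\operatorname{Re}\sqrt{1-4\lambda_1}$. Let $\varepsilon_0=1$ if $\lambda_1=1/4$, and $\varepsilon_0=0$ otherwise. The best known results for time-changes are due to Ravotti [R3]:

* the correlations have an asymptotic of order $t^{-1+\nu_0}$ if $\lambda_1<1/4$;
* they are $O(t^{-1}\log^2t)$ if $\lambda_1=1/4$;
* they are $O(t^{-1})$ if $\lambda_1>1/4$, and this is sharp for $\alpha$ near 1;
* the spectral densities are bounded away from frequency 0.

These results hold in finite Sobolev regularity. For smooth data we improve them as follows.

**Theorem C.** *Let $h$ be the horocycle flow of any compact hyperbolic surface. Let $\alpha,f_1,f_2$ be smooth, with $\mu^\alpha(f_1)=\mu^\alpha(f_2)=0$. For all $n\ge0$ and $\varepsilon>0$, as $t\to\infty$,*
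$$\frac{d^n}{dt^n}\Big(C^\alpha_{f_1,f_2}(t)-C_{\alpha f_1,\alpha f_2}(t)\Big)=O\big(t^{-\frac32(1-\nu_0)-n+\varepsilon}\big).\tag{1}$$
*Consequently*
$$\frac{d^n}{dt^n}C^\alpha_{f_1,f_2}(t)=O\big(t^{-1+\nu_0-n}(\log t)^{\varepsilon_0}\big).\tag{2}$$
*For $n=0$, the bound (2) is sharp for every surface and every $\alpha$.*

The case $n=1$ of (2) is the decay rate for coboundaries conjectured in a footnote to the introduction of [R3].

**Theorem D.** *For the flows in Theorem A(b),(c) with smooth $\alpha$, the spectral measures of smooth functions have $C^\infty$ densities on $\mathbb R\setminus\{0\}$.*

### Method

The usual shearing argument approximates the image under $h_t$ of a transverse arc by orbit segments. Ravotti's key observation in [R1] is that the shear can instead be undone exactly. He applies a $t$-dependent motion, built from the geodesic and opposite horocycle flows. The quantity being estimated changes by an explicit factor, and the tangent vector of the arc becomes bounded uniformly in $t$.

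As in [R1], we renormalize by the geodesic flow, but we work on the correlation integral, with a correcting motion that needs no algebraic structure. Let $g$ be the geodesic flow or its analogue. We slide each point of the sheared arc $s\mapsto h_tg_sx$ along its $h$-orbit until the arc becomes $s\mapsto g_sh_tx$. The cost is an explicit Jacobian.

The resulting identity (§3) can be iterated, and it involves only derivatives along $g$. We may therefore cut observables off to sets on which Birkhoff's theorem holds uniformly, however irregular these sets are in the other directions (§4). This replaces both unique ergodicity and Kushnirenko's condition. For the multiplicity (§5) we use functions supported in thin boxes, an idea from [FU, FFK].

## 2. Renormalizable flows

Let $g,h$ be continuous flows on a complete separable metric space $M$. Let $\mu$ be an ergodic $h$-invariant Borel probability measure that is not carried by one periodic orbit or fixed point. Then almost every $h$-orbit is non-periodic. Write
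$$Xf=\frac{d}{ds}\Big|_{s=0}f\circ g_s,\qquad S_tf(x)=\int_0^tf(h_ux)\,du .$$
Let $\mathcal B^k$ be the algebra of Borel functions $f$ such that $s\mapsto f(g_sx)$ is $C^k$ for every $x$, and $f,Xf,\dots,X^kf$ are bounded. Put $\mathcal B^\infty=\bigcap_k\mathcal B^k$.

**Definition.** The flow $(h,\mu)$ is *renormalizable of class $k$*, where $1\le k\le\infty$, if there are a continuous real function $\kappa\in\mathcal B^k$ and a number $\theta>0$ with the following properties. Put
$$J_s(x)=\exp\int_0^s\kappa(g_vx)\,dv,\qquad \ell_s(x,t)=S_tJ_s(x).$$
Then, for all $x,s,t$ and all bounded Borel $F$,
$$g_sh_tx=h_{\ell_s(x,t)}\,g_sx,\tag{H1}$$
$$\int F\circ g_s\cdot J_s\,d\mu=e^{\theta s}\int F\,d\mu.\tag{H2}$$

The function $\kappa$ may change sign, and $g$ need not preserve $\mu$.

**Theorem 1.** *Every renormalizable flow of class 1 has countable Lebesgue spectrum.*

We record some consequences of the definition. Put $b=\sup|\kappa|$. Then $e^{-b|s|}\le J_s\le e^{b|s|}$, so $\ell_s(x,\cdot)$ is an increasing bi-Lipschitz bijection of $\mathbb R$. By (H2),
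$$\mu(J_s)=e^{\theta s},\qquad \mu(\partial_sJ_s)=\theta e^{\theta s},\qquad \mu(\kappa)=\theta,\qquad \mu(g_sE)\le e^{2b|s|}\mu(E)\tag{3}$$
for all Borel sets $E$. By (H1) and a change of variable,
$$(S_{\ell_s(x,t)}f)(g_sx)=S_t(J_s\cdot f\circ g_s)(x).\tag{4}$$

**Lemma 2.** *Suppose $(h,\mu)$ is renormalizable of class $k$, $\log\alpha\in\mathcal B^{k+1}$, and $\alpha,X\alpha$ are continuous. Then $(h^\alpha,\mu^\alpha)$ is renormalizable of class $k$, with the same $g,\theta$ and with $\kappa^\alpha=\kappa+X\alpha/\alpha$.*

*Proof.* Time-changes preserve ergodicity and orbits. The cocycle associated with $\kappa^\alpha$ is $J_s^\alpha=J_s\cdot(\alpha\circ g_s)/\alpha$. Thus (H2) for $h^\alpha$ is (H2) for $h$ applied to $\alpha F$.

By (H1), $g_sh^\alpha_{\tau(x,t)}x=h^\alpha_{t'}g_sx$, where by (4)
$$t'=(S_{\ell_s(x,t)}\alpha)(g_sx)=S_t(\alpha J_s^\alpha)(x)=\int_0^{\tau(x,t)}J^\alpha_s(h_v^\alpha x)\,dv .$$
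This is (H1) for $h^\alpha$. ∎

**Proof of Theorem A from Theorem 1.** By Lemma 2, it suffices to show that each flow, before the time-change, is renormalizable of class $\infty$.

(a) Take $g_s=\exp(sX)$ and $\kappa=\theta=1$. The flow $g$ preserves Haar measure, and $g_sh_t=h_{e^st}g_s$.

(b) Let $g$ be the geodesic flow, with time oriented so that it expands the horocycles. Let $\kappa$ be their geodesic curvature. This function is continuous and satisfies the Riccati equation $X\kappa+\kappa^2+K=0$, where $K$ is the Gauss curvature. Hence $\kappa\in\mathcal B^\infty$. The map $g_s$ multiplies arclength along horocycles by the length $J_s$ of the unstable Jacobi field. This is (H1).

(c) Let $g$ be the Anosov flow and $v(x)$ the positive unit unstable vector. Put $J_s(x)=\|Dg_s\,v(x)\|$ and $\kappa=\partial_s\log J_s|_{s=0}$. All $s$-derivatives of $\log J_s(x)$ are continuous in $(s,x)$, so $\kappa\in\mathcal B^\infty$. Again (H1) holds.

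It remains to check (H2) in cases (b) and (c). The flow $h$ has no periodic orbits and is uniquely ergodic [M1, BM]. By (H1), $g_s$ conjugates the time-change of $h$ by $J_s$ to $h$. Thus $(g_s)_*(J_s\mu)$ is $h$-invariant, and it equals $c(s)\mu$ with $c(s)=\mu(J_s)$. The identity $J_{s+s'}=J_s\cdot J_{s'}\circ g_s$ gives $c(s+s')=c(s)c(s')$. Since $c$ is continuous, $c(s)=e^{\theta s}$. Finally, $\theta>0$ because $J_s>1$ for large $s$. ∎

The argument for (a) also applies to any continuous ergodic action of $\mathrm{SL}_2(\mathbb R)$ preserving a non-atomic probability measure, since its horocycle flow is mixing by the Howe–Moore theorem. This includes Teichmüller horocycle flows.

## 3. Straightening the sheared arcs

In §§3–5, $(h,\mu)$ is renormalizable of class at least 1. On $M\times(\mathbb R\setminus\{0\})$ define
$$\Phi_s(x,t)=(g_sx,\ell_s(x,t)).$$
This is a flow, by (4) and the cocycle identity for $J$. Think of $(x,t)$ as the orbit segment from $x$ to $h_tx$. By (H1), $\Phi_s$ moves both endpoints by $g_s$, however large $t$ is.

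Let $D$ denote differentiation along $\Phi$. For a function $f$ on $M$, put
$$f^-(x,t)=f(x),\qquad f^+(x,t)=f(h_tx),\qquad f^{\rm av}(x,t)=\frac{S_tf(x)}{t}.$$
Let $m=\kappa^{\rm av}$. From (H1) and (4) we get, for $f\in\mathcal B^1$,
$$Dt=tm,\qquad Df^\pm=(Xf)^\pm,\qquad Df^{\rm av}=(Xf+\kappa f)^{\rm av}-m f^{\rm av}.\tag{5}$$
In particular, $Df^\pm$ and $Df^{\rm av}$ are bounded uniformly in $t$. This is our counterpart of the key lemma of [R1].

For a function $a(x,t)$, write $[a](t)=\int_Ma(x,t)\,d\mu(x)$. Put $q=\kappa^++\kappa^--\theta-m$, which is bounded.

**Lemma 3.** *Let $a$ be bounded, Borel, and $C^1$ along $\Phi$-orbits, with $Da$ bounded. Then, as distributions on $\mathbb R\setminus\{0\}$,*
$$t\frac d{dt}[ma]=[Da+qa].$$

*Proof.* Let $\varphi\in C_c^\infty(\mathbb R\setminus\{0\})$. Substituting $t'=\ell_s(x,t)$ and then using (H2) gives
$$\iint\varphi(\ell_s(x,t))\,a(\Phi_s(x,t))\,J_s(h_tx)J_s(x)\,dt\,d\mu=e^{\theta s}\iint\varphi(t)\,a(x,t)\,dt\,d\mu .$$
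For $|s|\le1$, the left integrand is supported in a fixed compact set of $t$ and is uniformly Lipschitz in $s$. We may therefore differentiate at $s=0$:
$$\int\varphi'(t)\,t\,[ma]\,dt+\int\varphi(t)\,[Da+(\kappa^++\kappa^--\theta)a]\,dt=0 .$$
So $\frac d{dt}(t[ma])=[Da+qa]+[ma]$, which is the claim. ∎

Fix a smooth function $\omega:\mathbb R\to[0,1]$ equal to 0 on $(-\infty,\theta/4]$ and to 1 on $[\theta/2,\infty)$. For $t\ne0$, define the truncated correlation
$$C^\sharp_{f_1,f_2}=\big[\omega(m)\,f_1^+\,\overline{f_2^-}\big].$$
It is continuous, since $m$ is continuous in $t$ and $t\mapsto f_1\circ h_t$ is continuous in $L^2$. Put $\|f\|_X=\|f\|_2+\|Xf\|_2$.

**Proposition 4.**

*(i) There is a constant $B$, depending only on the system, with the following property. For $f_1,f_2\in\mathcal B^1$, the function $C^\sharp_{f_1,f_2}$ is locally Lipschitz on $\mathbb R\setminus\{0\}$, and*
$$|(C^\sharp_{f_1,f_2})'(t)|\le B\,\|f_1\|_X\|f_2\|_X\,|t|^{-1}\quad\text{for a.e. }t.$$

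*(ii) If the class is $\infty$ and $f_1,f_2\in\mathcal B^\infty$, then $C^\sharp_{f_1,f_2}$ is smooth on $\mathbb R\setminus\{0\}$, and its $n$-th derivative is $O(|t|^{-n})$ for every $n$.*

*Proof.* (i) Apply Lemma 3 to $a=\chi(m)f_1^+\overline{f_2^-}$, where $\chi(u)=\omega(u)/u$ is smooth. By (5), $m$ and $Dm$ are bounded, and
$$|Da+qa|\le B\,(|f_1|+|Xf_1|)^+\,(|f_2|+|Xf_2|)^- .$$
Now use the Cauchy–Schwarz inequality and the invariance of $\mu$.

(ii) Let $\mathcal A$ be the algebra generated by the functions $f^+,f^-,f^{\rm av}$ with $f\in\mathcal B^\infty$. Let $\mathcal I$ be the span of the functions $\chi(m)a$, where $a\in\mathcal A$ and $\chi$ is smooth and vanishes on $(-\infty,\theta/4]$.

All elements of $\mathcal I$ are bounded. The space $\mathcal I$ is stable under division by $m$, under multiplication by $q$, and, by (5), under $D$. For $c\in\mathcal I$, Lemma 3 gives
$$t\frac d{dt}[c]=[(D+q)(c/m)].$$
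By induction, $(t\frac d{dt})^nC^\sharp_{f_1,f_2}$ is a bounded function for every $n$. ∎

For compact hyperbolic surfaces, part (i) is essentially the estimate for coboundaries in [FU].

## 4. Absolute continuity

For $T>1$, define the closed set
$$E_T=\{x:\ m(x,t)\ge\theta/2\ \text{ for all }|t|\ge T\}.$$
If $f_2$ vanishes outside $E_T$, then
$$C_{f_1,f_2}(t)=C^\sharp_{f_1,f_2}(t)\qquad\text{for }|t|\ge T.\tag{6}$$
We now construct many such functions in $\mathcal B^1$. The next lemma is an almost-everywhere version of estimates of Marcus [M2].

**Lemma 5.** *There is a Borel set $Y$ of full measure such that, for $x\in Y$ and $|t|\to\infty$,*
$$\ell_s(x,t)/t\to e^{\theta s},\qquad m(g_sx,t)\to\theta,$$
*locally uniformly in $s$. The Borel sets*
$$Y_T=\{x\in Y:\ g_sh_ux\in E_T\ \text{ for all }|s|\le3,\ 0\le u\le1\}$$
*increase to $Y$ as $T\to\infty$.*

*Proof.* Let $Y$ be the set on which the conclusion of Birkhoff's theorem holds, in both time directions, for $J_s$ and $\partial_sJ_s$ with $s\in\mathbb Q$. Since $\kappa\in\mathcal B^1$, both families are locally Lipschitz in $s$ for the supremum norm. By (3), for $x\in Y$ we therefore have
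$$\frac{S_tJ_s(x)}t\to e^{\theta s},\qquad \frac{S_t(\partial_sJ_s)(x)}t\to\theta e^{\theta s},$$
locally uniformly in $s\in\mathbb R$. By (4),
$$m(g_sx,\ell_s(x,t))=\frac{S_t(\partial_sJ_s)(x)}{S_tJ_s(x)}\to\theta .$$
The second limit follows, because $\ell_s(x,\cdot)$ is a bijection with $|\ell_s(x,t)|\le e^{b|s|}|t|$.

For the last statement, note that $g_sh_ux=h_vg_sx$ with $|v|\le e^{3b}$, and that $|m(h_vy,t)-m(y,t)|\le2b|v|/|t|$ for all $y$. ∎

Fix a smooth function $\phi\ge0$ supported in $[-1,1]$ with integral 1. For an interval $I$, write $g_IR=\bigcup_{s\in I}g_sR$, and similarly for $h$. For a compact set $R\subset M$, put
$$w_R(x)=\int\phi(s)\,\mathbf 1_{g_{[-2,2]}R}(g_sx)\,ds .$$
Then $w_R\in\mathcal B^\infty$, and
$$\mathbf 1_{g_{[-1,1]}R}\le w_R\le\mathbf 1_{g_{[-3,3]}R},\qquad |Xw_R|\le\|\phi'\|_1\,\mathbf 1_{g_{[-3,3]}R}.\tag{7}$$

We use the convention $\widehat u(\lambda)=\int u(t)e^{-i\lambda t}dt$. Thus $\widehat{C_{f_1,f_2}}=2\pi\sigma_{f_1,f_2}$ as distributions.

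**Proposition 6.** *The spectrum on mean-zero functions is absolutely continuous.*

*Proof.* Let $f\in\mathcal B^1$ vanish outside some $E_T$. Choose $\zeta\in C_c^\infty(\mathbb R)$ equal to 1 on $[-T,T]$. The function $\zeta C_{f,f}$ has a smooth Fourier transform. By (6) and Proposition 4(i), the derivative of $r=(1-\zeta)C_{f,f}$ lies in $L^2(\mathbb R)$. Hence $\lambda\widehat r\in L^2(\mathbb R)$. It follows that $\sigma_{f,f}$ is absolutely continuous on $\mathbb R\setminus\{0\}$.

Such functions $f$ are dense in $L^2(\mu)$. Indeed, $\mathcal B^1$ is dense, as one sees by mollifying bounded continuous functions along $g$. Given $f_0\in\mathcal B^1$ and $\varepsilon>0$, Lemma 5 provides $T$ and a compact set $R\subset Y_T$ with $\mu(R)>1-\varepsilon$. Then $w_Rf_0\in\mathcal B^1$ vanishes outside $E_T$, and $\|w_Rf_0-f_0\|_2\le\varepsilon^{1/2}\sup|f_0|$.

So the spectral projection of any Lebesgue-null subset of $\mathbb R\setminus\{0\}$ vanishes on a dense set, and is therefore zero. By ergodicity, the spectral projection of $\{0\}$ is the projection onto the constants. ∎

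## 5. Infinite multiplicity

By (H1), each $g_s$ maps $h$-orbits onto $h$-orbits. Hence the *leaves* $\mathcal L(p)=g_{\mathbb R}h_{\mathbb R}p=h_{\mathbb R}g_{\mathbb R}p$ partition $M$. Call $p$ *free* if $(s,t)\mapsto h_tg_sp$ is injective.

**Lemma 7.** *Almost every point is free, and the leaf of a free point has measure zero.*

*Proof.* Let $P$ be the set of points fixed by some $g_s$ with $s\ne0$. Both $P$ and $h_{[0,1]}P$ are countable unions of closed sets. Let $p\in Y$ have a non-periodic $h$-orbit $O$, which we identify with $\mathbb R$.

Suppose that $g_sO=O$ for some $s\neq0$. Then $g_s$ acts on $O$ as an increasing homeomorphism $t\mapsto t_0+\ell_s(p,t)$. By Lemma 5, its asymptotic slope at both ends is $e^{\theta s}\ne1$. So its fixed set $F_s\subset O$ is non-empty and compact.

If also $g_{s'}O=O$ with $s'\ne0$, then $g_{s'}$ commutes with $g_s$ and preserves the order of $O$. It therefore fixes $\max F_s$. By symmetry, $\max F_s=\max F_{s'}$.

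This proves two facts. First, $O\cap P$ is always bounded above. Second, $O\cap P$ is non-empty whenever $g_sO=O$ for some $s\ne0$.

By the first fact and Poincaré recurrence, $h_{[0,1]}P$ is null, and hence so is $h_{\mathbb R}P$. By the second fact, for almost every $p$ the orbits $g_sO$, $s\in\mathbb R$, are pairwise distinct. They are non-periodic by (H1). So $p$ is free.

If $p$ is free, the sets $h_{[j,j+1)}g_{\mathbb R}p$, $j\in\mathbb Z$, are disjoint and have equal measure. They are therefore null. ∎

**Proof of Theorem 1.** By Proposition 6, the mean-zero subspace has a spectral decomposition $\int^\oplus H_\lambda\,d\lambda$, where $H_\lambda=0$ is allowed. We must show that $\dim H_\lambda=\infty$ for almost every $\lambda$.

Fix $n\in\mathbb N$ and $\Lambda>1$, and put
$$I=\{\lambda:1/\Lambda\le|\lambda|\le\Lambda\},\qquad d=\frac{e^{-3b}}{2\Lambda}.$$
Let $T>1$ be so large that $\mu(Y_T)>0$. The constants $B_1,B_2,c_0$ below do not depend on $T$.

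*Step 1: thin boxes.* Choose a compact set $Q\subset Y_T$ of positive measure consisting of free points. Replacing $Q$ by the support of $\mu|_Q$, we may assume that its non-empty relatively open subsets have positive measure. By Lemma 7, there are $p_1,\dots,p_n\in Q$ in distinct leaves. For $\rho>0$, define the compact sets of positive measure
$$R_i=h_{[0,d]}\{x\in Q:\operatorname{dist}(x,p_i)\le\rho\},\qquad V_i=g_{[-1,1]}R_i,\qquad W_i=g_{[-3,3]}R_i .$$
Then $W_i\subset E_T$. We claim that, for small $\rho$,
$$h_tW_j\cap W_i=\emptyset\quad\text{whenever }|t|\le T\text{ and either }i\ne j\text{ or }|t|\ge1/\Lambda.\tag{8}$$

If not, let $\rho\to0$ and pass to a subsequence. We obtain
$$h_tg_sh_up_j=g_{s'}h_{u'}p_i$$
with $|s|,|s'|\le3$, with $u,u'\in[0,d]$, and with $(i,j,t)$ as in (8). Since the leaves are distinct, $i=j$. Freeness and (H1) then give $s=s'$ and $t=\ell_s(p_i,u')-\ell_s(p_i,u)$. Thus $|t|\le e^{3b}d<1/\Lambda$, a contradiction. Fix $\rho$ for which (8) holds.

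*Step 2: test functions.* Put $f_i=\mu(V_i)^{-1/2}w_{R_i}$. Since $W_i=g_{-2}V_i\cup V_i\cup g_2V_i$, (3) gives $\mu(W_i)\le(1+2e^{4b})\mu(V_i)$. By (7), $\|f_i\|_X\le B_1$.

By (8), we can write
$$C_{f_i,f_j}=\delta_{ij}c_i+r_{ij},\qquad c_i=C_{f_i,f_i}\mathbf 1_{\{|t|\le1/\Lambda\}},\qquad r_{ij}=C_{f_i,f_j}\mathbf 1_{\{|t|\ge T\}} .$$

*Step 3: short times.* Every point of $V_i$ lies on an $h$-orbit segment of the form $g_sh_{[0,d]}x\subset V_i$ with $|s|\le1$. The length of this segment is between $e^{-b}d$ and $e^bd<1/\Lambda$. Hence
$$\int c_i\,dt\ge\frac1{\mu(V_i)}\int_{V_i}\operatorname{Leb}\{|t|\le1/\Lambda:h_ty\in V_i\}\,d\mu(y)\ge e^{-b}d .$$
The function $c_i$ is even and non-negative, and $\cos1>1/2$. Therefore
$$\widehat c_i(\lambda)\ge c_0:=e^{-b}d/2\qquad\text{for }|\lambda|\le\Lambda.\tag{9}$$

*Step 4: long times.* By (8), $C_{f_i,f_j}(\pm T)=0$. Together with (6) and Proposition 4(i), this shows that $r_{ij}$ is Lipschitz on $\mathbb R$, with
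$$\|r_{ij}'\|^2_{L^2(\mathbb R)}\le2B^2B_1^4/T .$$
On $\mathbb R\setminus\{0\}$ its Fourier transform is the function $e_{ij}(\lambda)=\widehat{r'_{ij}}(\lambda)/(\sqrt{-1}\,\lambda)$. By Plancherel's theorem,
$$\int_I\sum_{i,j}|e_{ij}|^2\,d\lambda\le B_2/T.\tag{10}$$

*Step 5: conclusion.* For almost every $\lambda\in I$, the Gram matrix of the components in $H_\lambda$ of the functions $f_i-\mu(f_i)$ is
$$\frac{d\sigma_{f_i,f_j}}{d\lambda}=\frac1{2\pi}\big(\delta_{ij}\widehat c_i(\lambda)+e_{ij}(\lambda)\big).$$
By (10), the matrix $(e_{ij}(\lambda))$ has norm less than $c_0$ outside a subset of $I$ of measure at most $B_2/(c_0^2T)$. Outside that subset, (9) shows that the Gram matrix is invertible. Thus
$$\operatorname{Leb}\{\lambda\in I:\dim H_\lambda<n\}\le B_2/(c_0^2T).$$
The left side does not depend on $T$, so it is zero. Since $n$ and $\Lambda$ were arbitrary, the theorem follows. ∎

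## 6. Quantitative results

In this section all flows are renormalizable of class $\infty$. Call a function $u$ a *symbol* if it is smooth for large $t$ and $u^{(n)}(t)=O(t^{-n})$ for every $n\ge0$.

### Proof of Theorem D

By unique ergodicity, $m(x,t)\to\theta$ uniformly in $x$. So $E_T=M$ for large $T$. By (6) and Proposition 4(ii),
$$C^{(n)}_{f_1,f_2}(t)=O(|t|^{-n})\quad\text{as }|t|\to\infty,\qquad f_1,f_2\in\mathcal B^\infty.\tag{11}$$
Let $r=(1-\zeta)C_{f,f}$, as in Proposition 6. For every $j$, the function $(1+|t|)^jr^{(j+2)}$ is integrable. Hence $\lambda^{j+2}\widehat r$ is $C^j$. Since $\zeta C_{f,f}$ has a smooth Fourier transform, the theorem follows. ∎

### Smoothing

Fix $\varepsilon\in(0,1)$ and an integer $N\ge2/\varepsilon$. Choose a real even function $\xi\in C_c^\infty(-\frac12,\frac12)$ with integral 1 whose moments of orders $1,\dots,N-1$ vanish. Then $\psi=\xi*\xi$ satisfies the same moment conditions. Write $\psi_L(v)=L^{-1}\psi(v/L)$, and define $\xi_L$ likewise.

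For a symbol $u$ and $L=t^{1-\varepsilon}$, Taylor's formula gives
$$u^{(n)}(t)=(u^{(n)}*\psi_L)(t)+O(t^{-n-2}).\tag{12}$$

The next proposition extends the doubling of the equidistribution exponent found in [R1].

**Proposition 8.** *Let $0<\delta\le1/2$ and $f_1,f_2\in\mathcal B^\infty$. Suppose that $\|S_tF\|_2=O(t^{1-\delta})$ for $F=f_1$, $F=f_2$ and $F=\kappa-\theta$. Then $C_{f_1,f_2}(t)=O(t^{-2\delta+\varepsilon})$ for every $\varepsilon>0$.*

*Proof.* We omit the subscripts of $C$ and $C^\sharp$. By Chebyshev's inequality,
$$|C(t)-C^\sharp(t)|\le\sup|f_1|\,\sup|f_2|\;\mu\{m(\cdot,t)<\theta/2\}=O(t^{-2\delta}).$$
Since $C^\sharp$ is a symbol, (12) gives $C(t)=(C*\psi_L)(t)+O(t^{-2\delta})$.

Now $(C*\psi_L)(t)=\langle\tilde f_1\circ h_t,\tilde f_2\rangle$, where
$$\tilde f_j=\int\xi_L(v)\,f_j\circ h_v\,dv=-\int\xi_L'(v)\,S_vf_j\,dv .$$
By hypothesis, $\|\tilde f_j\|_2=O(L^{-\delta})$. So $C(t)=O(t^{-2\delta(1-\varepsilon)})$. ∎

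### Proof of Theorem B

Let $0<2\delta<\eta(1)$, and let $F\in\mathcal C$ have $\mu$-mean zero. Expanding the square gives $\|S_tF\|_2=O(t^{1-\delta})$.

We use the Rademacher–Menshov argument. An interval $[0,r]\subset[0,2^n]$ is a union of at most one dyadic interval of each length $2^j$, $0\le j\le n$, and an interval of length less than 1. There are $2^{n-j}$ dyadic intervals of length $2^j$. Bounding the maximum over them by the square root of the sum of squares, and using $\delta<1/2$, we get
$$\Big\|\sup_{0\le r\le2^n}|S_rF|\Big\|_2\le\sup|F|+\sum_{j=0}^n2^{(n-j)/2}\|S_{2^j}F\|_2=O(2^{n(1-\delta)}).$$

Now let $f\in\mathcal C$ have $\mu^\alpha$-mean zero. Its ergodic integral under $h^\alpha$ up to time $t$ is $S_r(\alpha f)(x)$, for some $r=r(x,t)\le t\sup(1/\alpha)$. Its norm in $L^2(\mu^\alpha)$ is therefore $O(t^{1-\delta})$. This applies in particular to $f=X\alpha/\alpha=\kappa^\alpha-\theta$.

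Proposition 8, applied to $h^\alpha$, gives $\eta(\alpha)\ge2\delta$. Hence $\eta(\alpha)\ge\eta(1)$. Since $h$ is the time-change of $h^\alpha$ by $1/\alpha$, the same argument gives the reverse inequality. ∎

### Proof of Theorem C

We use three known results. In the first two, $F,F_1,F_2$ are smooth and have $\mu$-mean zero.

* **Burger [B], Flaminio–Forni [FF].** If $\frac{1+\nu_0}2<\beta<1$, then $\sup_x|S_tF(x)|=O(t^\beta)$ for $t>0$.
* **Ratner [Ra].** $C_{F_1,F_2}(t)=O(t^{-1+\nu_0}(\log t)^{\varepsilon_0})$ as $t\to\infty$.
* **Young [Y].** Let $\beta>1/2$. If $w,z$ have $\beta$-Hölder seminorms $|w|_\beta,|z|_\beta$ on $[0,R]$ and $w(0)=0$, then $|\int_0^Rw\,dz|\le C_\beta|w|_\beta|z|_\beta R^{2\beta}$.

Fix $\beta\in(\frac{1+\nu_0}{2},1)$. Put $F_j=\alpha f_j$ and $L=t^{1-\varepsilon}$. The substitution $v=\tau(x,r)$ in the convolution gives
$$(C^\alpha_{f_1,f_2}*\psi_L)(t)=\int_M\int_{\mathbb R}\psi_L(\tau(x,r)-t)\,F_1(h_rx)\overline{F_2(x)}\,dr\,d\mu .$$
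Replace $(x,r)$ by $(h_ux,r-u)$ and average over $u\in[0,t]$. We have $\tau(y,r)=r+O(|r|^\beta)$ uniformly in $y$. So for large $t$ only $0<r-u<2t$ contributes, and the expression equals
$$\frac1t\int_M\int_0^t\int_0^{3t}\psi_L\big(\tau(x,r)-\tau(x,u)-t\big)\,F_1(h_rx)\overline{F_2(h_ux)}\,dr\,du\,d\mu .$$
By Fourier inversion, this is
$$\frac1{2\pi t}\int_{\mathbb R}\widehat\psi(L\lambda)\,e^{-i\lambda t}\int_MI_1^\alpha\,\overline{I_2^\alpha}\,d\mu\,d\lambda,\qquad I_j^\alpha=\int_0^{t_j}e^{i\lambda\tau(x,r)}F_j(h_rx)\,dr,\tag{13}$$
where $t_1=3t$ and $t_2=t$. The same formula holds for $(C_{F_1,F_2}*\psi_L)(t)$, with $I_j^\alpha$ replaced by $I_j=\int_0^{t_j}e^{i\lambda r}F_j(h_rx)\,dr$.

The following estimates are uniform in $x$ and $\lambda$. Integration by parts gives
$$|I_j^\alpha|+|I_j|=O\big(t^\beta(1+|\lambda|t)\big).$$
Next, $I_j^\alpha-I_j=\int_0^{t_j}w\,dz$, where
$$z(r)=S_rF_j(x),\qquad w(r)=e^{i\lambda r}\big(e^{i\lambda S_r(\alpha-1)(x)}-1\big).$$
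Here $|z|_\beta=O(1)$ and $w(0)=0$. For $r,r'\in[0,3t]$,
$$|w(r)-w(r')|=O\big(|\lambda||r-r'|^\beta+\lambda^2t^\beta|r-r'|\big).$$
Hence $|w|_\beta=O(t^{-1}(1+|\lambda|t)^2)$, and Young's inequality gives
$$|I_j^\alpha-I_j|=O\big(t^{2\beta-1}(1+|\lambda|t)^2\big).$$

Let $\Delta=C^\alpha_{f_1,f_2}-C_{F_1,F_2}$. Inserting these bounds in (13), we obtain
$$(\Delta*\psi_L)(t)=O\Big(t^{3\beta-2}\int|\widehat\psi(L\lambda)|(1+|\lambda|t)^3\,d\lambda\Big)=O(t^{3\beta-3+4\varepsilon}).$$
By (11), applied to both flows, $\Delta$ is a symbol. So (12) gives $\Delta(t)=O(t^{3\beta-3+4\varepsilon})$. Applying (12) again, and moving the derivatives onto $\psi_L$, gives
$$\Delta^{(n)}(t)=O(t^{3\beta-3+4\varepsilon}L^{-n})+O(t^{-n-2}).$$
Taking $\beta$ close to $(1+\nu_0)/2$ and $\varepsilon$ small proves (1).

For the horocycle flow itself, $m=1$ and $q=0$. Lemma 3 then reads
$$tC'_{F_1,F_2}=C_{XF_1,F_2}+C_{F_1,XF_2}.$$
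Iterating this identity and using Ratner's bound proves (2) for $\alpha=1$. The general case follows from (1), since $\frac32(1-\nu_0)>1-\nu_0$.

For sharpness, let $F$ be a normalized real Laplace eigenfunction with eigenvalue $\lambda_1$, lifted to the unit tangent bundle. Take $f_1=f_2=F/\alpha$. Then $C_{F,F}(t)$ is the spherical function $P_{(\nu-1)/2}(1+t^2/2)$, where $\nu=\sqrt{1-4\lambda_1}$. The classical asymptotics of Legendre functions give, with $c\ne0$,
$$C_{F,F}(t)=\begin{cases}(c+o(1))\,t^{-1+\nu_0},&\lambda_1<1/4,\\[2pt] (c+o(1))\,t^{-1}\log t,&\lambda_1=1/4,\\[2pt] \big(c\cos(|\nu|\log t+c')+o(1)\big)\,t^{-1},&\lambda_1>1/4.\end{cases}$$
By (1), $C^\alpha_{f_1,f_2}$ has the same asymptotics. ∎
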